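\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Qcal}{\mathcal Q}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\sK}{\mathsf K}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\Ma}{\overline{M}_g(\alpha)}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Proj}{Proj}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

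\title[The Hassett--Keel program is not modular]{Counterexamples to modularity in the Hassett--Keel program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every even genus $g\geq6$, some log canonical model of $\oM_g$ is not a moduli space of Gorenstein curves, and that in genus $6,7,9$ and $10$ some log canonical model is not a moduli space of curves of any kind. Moduli stacks are required to agree with $\oM_g$ along the divisors that are not contracted.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
The log canonical models of the moduli stack of stable curves are the varieties
\[\Ma=\Proj\bigoplus_{m\geq0}H^0\bigl(\oM_g,\lfloor m(K+\alpha\delta)\rfloor\bigr),\qquad\alpha\in[0,1]\cap\QQ.\]
Hassett and Keel proposed to describe them as moduli spaces of increasingly singular curves. Alper, Fedorchuk and Smyth \cite{AFS} formulated this expectation as the \emph{modularity principle}: $\Ma$ should be the good moduli space of an open substack of the stack of Gorenstein curves with ample dualising sheaf. The principle has guided the subject in two directions.
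\begin{itemize}[leftmargin=0.5cm]
\item It has been verified for $\alpha>2/3-\varepsilon$ in every genus \cite{HH1,HH2,AFSvdW}, and all the models have been described in genus at most four, see \cite{Has,HL,ADLW}.
\item It motivates the study of Gorenstein curve singularities. Battistella \cite{Bat} classified those of genus three, noting that the program appears to need only Gorenstein singularities. Chen and Yu \cite{CY} developed his link with abelian differentials in all genera. An intrinsic candidate for the stacks, based on $\Theta$-stability, is proposed in \cite[\S6.3]{AHL} and studied by Tasin and Viviani \cite{TV}.
\end{itemize}

We show that the expectation fails, even if the Gorenstein condition is given up. Suppose that $K+\alpha\delta$ is big, and let $f_\alpha\colon\oM_g\dashrightarrow\Ma$ be the natural birational map. By a \emph{modular interpretation} of $\Ma$ we mean:
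\begin{enumerate}[label=(\alph*),leftmargin=0.8cm]
\item an algebraic stack $\Ucal$ of finite type with affine diagonal, and a good moduli space $\phi\colon\Ucal\to\Ma$;
\item a \emph{family of curves} $\Xcal\to\Ucal$, i.e. a flat, proper, representable morphism with connected fibres of dimension one;
\item\label{def:c} an open substack $\Vcal\subseteq\oM_g$ containing the generic point of every divisor that $f_\alpha$ does not contract, and a morphism $\iota\colon\Vcal\to\Ucal$ such that $\phi\circ\iota=f_\alpha$ and $\iota^*\Xcal$ is the universal curve.
\end{enumerate}
The curves may be non-reduced or have embedded points, and $\Ucal$ need not be normal, nor open in the stack of all curves. Condition \ref{def:c} holds for the stacks of \cite{AFS} as soon as the worse-than-nodal curves have codimension at least two (\S\ref{sec:modular}). This is the hypothesis under which the principle is applied there.

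\begin{theorem*}
Let $(g,\alpha)$ be as in the table below, where $\varepsilon>0$ is small enough, depending on $g$. Then $K+\alpha\delta$ is big, and the following holds.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=0.8cm]
\item In the first four rows, $\Ma$ has no modular interpretation.
\item In the last row, every modular interpretation of $\Ma$ contains a curve that is not Gorenstein. Moreover, $\Vcal$ must omit some stable curve lying outside the stable base locus of $K+\alpha\delta$.
\end{enumerate}
\end{theorem*}

\begin{center}\small
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|c|c|c||c|c|c|}
\hline
case & $g$ & $\alpha$ & $S$ & $H$ & $s_0$\\
\hline\hline
(Q) & $6$ & $\frac38$ & $\PP^2$ & $\OO(2)$ & $7+\frac6g$\\ \hline
(D6) & $7$ & $\bigl(\frac4{15},\frac{17}{54}\bigr]$ & sextic del Pezzo & $-K_S$ & $7+\frac5g$\\ \hline
(D8) & $9$ & $\bigl(\frac{19}{68}-\varepsilon,\frac{19}{68}\bigr]$ & $\PP^1\times\PP^1$ & $-K_S$ & $7+\frac5g$\\ \hline
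(D9) & $10$ & $\bigl(\frac4{15}-\varepsilon,\frac4{15}\bigr]$ & $\PP^2$ & $-K_S$ & $7+\frac5g$\\ \hline
(Tri) & even, $\geq8$ & $\bigl(\frac{g+12}{7g+6}-\varepsilon,\frac{g+12}{7g+6}\bigr]$ & $\PP^1\times\PP^1$ & $\OO(1,\frac g2-1)$ & $7+\frac6g$\\ \hline
\end{tabular}
\end{center}
\medskip

In genus seven $K+\frac4{15}\delta$ is no longer big, so the theorem covers the whole end of the program. For the stacks defined by $\Theta$-stability, no assumption like \ref{def:c} is needed, and we answer \cite[Question 1.1]{TV} in the negative.

\begin{cor*}
Let $g\geq6$ be even and $\alpha=\frac{g+12}{7g+6}$. The smoothable $\alpha$-semistable Gorenstein curves do not form a stack with a projective good moduli space to which $K+\alpha\delta$ descends as an ample class. This remains true if one admits non-reduced Gorenstein curves with $\omega$ ample, $h^0(\OO)=1$ and $h^1(\omega^2)=0$.
\end{cor*}

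The right half of the table records the source of the failure. The curves in the linear system $\Pi=|H-K_S|$ are plane quintics, quadric sections of a del Pezzo surface, or trigonal curves. We prove that the whole of $\Pi$, including its non-reduced members, is sent to a single point of $\Ma$; past the critical value, one first blows up. If a curve sat over that point, it would produce a non-zero class of square zero in $H^2(S,\QQ)$. There is none on $\PP^2$, and for a Gorenstein curve the class would be $H$.

The curves in $\Pi$ have been studied before. Fedorchuk and Jensen \cite{FJ} used second Hilbert points to contract the trigonal locus, which is swept out by families of slope $7+6/g$ in even genus \cite{DP}. Syzygy points were introduced in \cite{DFS}, following a suggestion of Keel. The fact that a del Pezzo surface and its quadric sections have the same linear syzygies appears in \cite{ABS,Fed}. The new ingredients here are the extension past the critical value and the topological obstruction.

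Section \ref{sec:context} collects the background, Section \ref{sec:contraction} constructs the contraction of $\Pi$, and Section \ref{sec:obstruction} derives the obstruction. We do not treat odd genera $g\geq11$, nor, apart from the Corollary, stacks violating \ref{def:c}. The ground field is $\CC$.

\section{Geometric context}\label{sec:context}

\subsection{Divisors on $\oM_g$}
Put $L_s=s\lambda-\delta$. Then $K+\alpha\delta=(2-\alpha)L_s$ for $s=13/(2-\alpha)$, and we always let $s$ and $\alpha$ correspond in this way. The number $s_0$ in the table corresponds to the largest $\alpha$ in its row. If $K+\alpha\delta$ is big, $\Ma$ is a normal projective variety \cite[Corollary 1.2.1]{BCHM}. We shall use Mumford's formulae
\begin{equation}\label{eq:mumford}
\det\pi_*\omega^2=13\lambda-\delta,\qquad\det\pi_*\omega^3=37\lambda-3\delta.
\end{equation}

\subsubsection{Cornalba--Harris} The class $L_s$ is ample for $s>11$ \cite{CH}.

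\begin{lem}\label{lem:big}
Let $s_1<s<12$, and let $F$ be a non-zero section of a positive multiple of $L_{s_1}$. Then $L_s$ is big, and $F$ vanishes on every divisor contracted by $f_\alpha$.
\end{lem}
\begin{proof}
The class $L_s$ is a positive combination of $L_{s_1}$ and $L_{12}$. So a multiple of $L_s$ embeds the open subset $\{F\neq0\}$ of the coarse moduli space.
\end{proof}

\subsubsection{Farkas--Popa} Let $a\lambda-\sum b_i\delta_i$ be the class of the closure of an effective divisor on $\mathcal M_g$. By \cite[Theorem 1.1]{FP},
\begin{equation}\label{eq:FP}
b_1\geq12b_0-a,\qquad b_i\geq(6i+18)b_0-(i+1)a\quad\text{for }2\leq i\leq9.
\end{equation}

\subsection{Condition \ref{def:c}}\label{sec:modular}
Let $\Ucal$ be open in the stack of curves, with a good moduli space $\phi\colon\Ucal\to\Ma$ extending $f_\alpha$. Suppose that the complement of $\Vcal=\Ucal\cap\oM_g$ has codimension at least two in $\Ucal$. Then \ref{def:c} holds. Indeed, let $D$ be a prime divisor whose image $D'$ is a divisor. As $\phi$ is surjective and $D'$ is generically Cartier, $\Ucal$ has a point of codimension one over the generic point of $D'$. This point lies in $\Vcal$, and it is the generic point of $D$ because $f_\alpha$ is birational.

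\subsection{Invariant theory}

\subsubsection{Kempf}\label{sec:Kempf} Let $v\neq0$ be a vector in a representation of $\SL_g$, and let $R$ be a reductive subgroup fixing the line $\CC v$. If the orbit of $v$ is not closed, then $v$ has a limit along a non-trivial one-parameter subgroup that commutes with $R$ \cite[\S\S3--4]{Kempf}. Fixing the line is enough: Kempf's optimal parabolic subgroup does not change when $v$ is rescaled, so one of its Levi subgroups contains $R$.

\subsubsection{Alper--Hall--Rydh}\label{sec:AHR} Let $\Ucal\to M$ be a good moduli space, with $\Ucal$ of finite type and with affine diagonal. Let $x\in M$ be a closed point, and $G$ the reductive stabiliser of the closed point of $\Ucal$ over it. By \cite[Theorem 4.12]{AHR}, over an \'etale neighbourhood of $x$ the morphism becomes $[Z/G]\to Z\git G$, where $Z$ is an affine $G$-scheme with a fixed point $o$ over $x$.

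\subsubsection{Kempf--Ness} Embed $Z$ in a representation of $G$ so that $o$ is the origin. Fix a maximal compact subgroup $\sK\subseteq G$ and a $\sK$-invariant Hermitian norm, and set $Z_r=\{z\in Z:|z|<r\}$.

\begin{lem}\label{lem:KN}
For every $r>0$, the image of $o$ has an analytic neighbourhood $\Omega\subseteq Z\git G$ with the following property. If $P$ is a $G$-torsor over a manifold, and $e\colon P\to Z$ is a continuous equivariant map lying over $\Omega$, then $P$ has a $\sK$-subtorsor that $e$ maps into $Z_r$. Any two are homotopic through such subtorsors.
\end{lem}
\begin{proof}
We use \cite{KN}. The vectors of minimal norm in their orbit form a closed cone, which meets every closed orbit and meets the null cone only at the origin. Hence the images of the minimal vectors of norm at least $r$ avoid a neighbourhood $\Omega$ of the image of $o$. Every orbit over $\Omega$ then meets $Z_r$, since its closure does.

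A $\sK$-subtorsor is a section of $P/\sK$, and we have just seen that sections with $|e|<r$ exist locally. The fibres $G/\sK$ are complete, simply connected and non-positively curved, and $|e|^2$ is geodesically convex on them. So we may glue local sections by taking centres of mass, weighted by a partition of unity. Geodesics provide the homotopies.
\end{proof}

\subsection{Canonical curves on surfaces}
Fix a row of the table. We write (D) for any of (D6), (D8), (D9). The surface $S$ is del Pezzo, with $H^1(T_S)=H^2(T_S)=0$. The space $V=H^0(S,H)$ has dimension $g$ and embeds $S$ in $\PP=\PP^{g-1}$. The image is arithmetically Cohen--Macaulay, and its ideal is generated by quadrics. In case (D) the syzygies among the quadrics are generated by linear ones, because this holds for a hyperplane section, an elliptic normal curve of degree at least six \cite{Green}. Set
\[U=H^0(S,H-K_S),\qquad\Pi=|H-K_S|\simeq\PP^n,\qquad W=H^0(\Omega_S(H))^\vee.\]
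In all cases $n\geq18$. By adjunction, \emph{every} $C\in\Pi$ satisfies $h^0(\OO_C)=1$, $\omega_C=\OO_C(1)$ and $V=H^0(\omega_C)$.

\begin{lem}\label{lem:integral}
The non-integral curves have codimension at least three in $\Pi$.
\end{lem}
\begin{proof}
Only in case (D6) are there negative curves. They are the six lines, and containing one of them imposes three conditions on a quadric section. Any other non-integral member is a sum $C_1+C_2$ of non-zero effective nef divisors. By Riemann--Roch and Kodaira vanishing, such sums with given classes have codimension $C_1\cdot C_2$.

This number is at least four for plane curves of degree at least five, and at least three on $\PP^1\times\PP^1$ when both degrees are at least three. In case (D6) we may assume that $d=H\cdot C_1$ lies between $2$ and $6$. The Hodge index theorem then gives $C_1\cdot C_2=2d-C_1^2\geq2d-d^2/6>3$.
\end{proof}

For $C\subset\PP$, with ideal $\bigoplus I_m(C)$, define
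\[\sigma(C)=\begin{cases}I_2(C)\subset\Sym^2V&\text{in cases (Q) and (Tri),}\\ \ker\bigl(V\otimes I_2(C)\to I_3(C)\bigr)\subset V\otimes\Sym^2V&\text{in case (D).}\end{cases}\]
These are the second Hilbert point and the first syzygy point. We call a curve $C$ \emph{regular} if $H^1(\OO_C(2))=0$ and $\Sym^2V\to H^0(\OO_C(2))$ is onto. In case (D) we also require the same in degree three, and that $V\otimes I_2(C)\to I_3(C)$ be onto. Regularity is an open condition, and $\sigma$ defines a morphism to a Grassmannian on any flat family of regular curves.

\begin{lem}\label{lem:sigma}
Every $C\in\Pi$ is regular and has $\sigma(C)=\sigma(S)$. Conversely, any curve with $\sigma(C)=\sigma(S)$ lies on $S$.
\end{lem}
\begin{proof}
In cases (Q) and (Tri), the line bundle $\OO_S(2H-C)=\OO_S(H+K_S)$ has no cohomology. So $I_2(C)=I_2(S)$, and all the claims follow.

In case (D), $C$ is arithmetically Cohen--Macaulay with $I(C)=I(S)+(q)$ for a quadric $q$, hence regular. No linear syzygy involves $q$, as $I(S)$ is prime. For the converse, it suffices to see that no proper subspace $I'\subset I_2(S)$ has $\sigma(S)\subseteq V\otimes I'$. Otherwise, some member of a basis of $I_2(S)$ would occur in no linear syzygy, and thus in no syzygy at all. But it occurs in the Koszul syzygies.
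\end{proof}

\begin{lem}\label{lem:normal}
For $C\in\Pi$ we have $H^1(N_{C/\PP})=0$. The quotients of $H^0(N_{C/\PP})$ by the span of $H^0(N_{C/S})$ and $\mathfrak{sl}(V)$ form the vector bundle $W\otimes\OO_\Pi(-1)$.
\end{lem}
\begin{proof}
Write $N=N_{S/\PP}$. The Euler sequence and the vanishing of $H^1(T_S)$ and $H^2(T_S)$ show that $H^1(N)=0$ and that $\mathfrak{sl}(V)\to H^0(N)$ is onto. In the sequence
\[0\to\OO_S(K_S-H)\to V^\vee\otimes\OO_S(K_S)\to T_\PP|_S(-C)\to0,\]
the first map induces an isomorphism on cohomology, by Serre duality. Hence $H^i(N(-C))=H^{i+1}(T_S(K_S-H))$. This is $W$ for $i=1$ and zero for $i=2$. It follows that $H^1(N|_C)=0$, and that the cokernel of $H^0(N)\to H^0(N|_C)$ is $W$.

Since $H^1(N_{C/S})=0$, we conclude by the sequence $0\to N_{C/S}\to N_{C/\PP}\to N|_C\to0$. The twist arises because the ideal of the universal curve in $S\times\Pi$ is $\OO_S(K_S-H)\boxtimes\OO_\Pi(-1)$.
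\end{proof}

\section{Contraction of the linear system}\label{sec:contraction}
Let $\Gamma=\SL(V)$, and let $R\subset\Gamma$ be the stabiliser of $S$. It is an extension of $\operatorname{Aut}(S,H)$ by a finite group, so it is reductive. All its characters have finite order.

\subsection{The Hilbert scheme}\label{sec:hilb}
Consider the locus in the Hilbert scheme of $\PP$ of regular l.c.i. curves with
\[h^0(\OO_C)=1,\qquad H^1(N_{C/\PP})=0,\qquad\omega_C\simeq\OO_C(1),\qquad V=H^0(\OO_C(1)).\]
It is open and smooth. To see that the last two conditions are open, note that nearby curves have $h^1(\OO_C(1))=1$, by semicontinuity and Riemann--Roch. So the isomorphism $\OO_C(1)\to\omega_C$ deforms.

Let $\Hcal$ be the component of this locus containing $\Pi$, and $\pi\colon\Ccal\to\Hcal$ the universal curve. The discriminant in $\Pi$ is irreducible and generically parametrises one-nodal curves. By Lemma \ref{lem:integral}, the curves that are not irreducible and stable thus have codimension at least two in $\Pi$. So no divisor of $\Hcal$ consisting of such curves meets $\Pi$. We remove all those divisors from $\Hcal$.

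The stable locus of $\Hcal$ is a $\operatorname{PGL}(V)$-torsor over an open substack of $\oM_g$. This substack contains the generic point of $\Delta_0$. By the theorems of Noether and Enriques--Petri, it also contains all smooth curves other than the hyperelliptic ones and, in case (D), the trigonal ones. Hence the only divisors it can miss are the $\Delta_i$ with $i\geq1$.

Define a line bundle $\xi$ on $\Hcal$ by $\omega_\pi=\OO(1)\otimes\pi^*\xi$. Then $\lambda=g\xi$, and $\xi|_\Pi=\OO_\Pi(1)$ by adjunction. We compute the pullback of the Pl\"ucker bundle on the stable locus, using \eqref{eq:mumford}. In cases (Q) and (Tri) it is
\[\det\pi_*\OO(2)=13\lambda-\delta-(6g-6)\xi=L_{s_0}.\]
In case (D) it is $g\det\pi_*\OO(2)-\det\pi_*\OO(3)$, that is
\[g\bigl(13\lambda-\delta-(6g-6)\xi\bigr)-\bigl(37\lambda-3\delta-(15g-15)\xi\bigr)=(g-3)L_{s_0}.\]
Set $c=1$ or $c=g-3$ accordingly. For $m$ sufficiently divisible, $mL_s$ therefore pulls back to
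\begin{equation}\label{eq:bundle}
\sigma^*\OO(m/c)\otimes\xi^{-j},\qquad j=mg(s_0-s).
\end{equation}
By Hartogs' theorem, a section of $mL_s$ on $\oM_g$ gives a $\Gamma$-invariant section of \eqref{eq:bundle} on all of $\Hcal$. Conversely, an invariant section gives a rational section on $\oM_g$, with poles at most along the $\Delta_i$, $i\geq1$. We use the same letter for both.

\subsection{Sections at the critical value}

\begin{lem}\label{lem:closed}
The Pl\"ucker vector of $\sigma(S)$ has a closed $\Gamma$-orbit.
\end{lem}
\begin{proof}
We apply \S\ref{sec:Kempf}. Except in case (D6), $V$ is an irreducible representation of $R$, so no non-trivial one-parameter subgroup commutes with $R$.

In case (D6), $V$ has a basis $x_0,\dots,x_6$ indexed by the lattice points of a hexagon, with $x_0$ at the centre. The span $V'$ of $x_1,\dots,x_6$ is irreducible under $R$. Up to multiples, the only subgroup to consider has weight $6$ on $x_0$ and $-1$ on $V'$. We have $\dim\sigma(S)=7\cdot9-47=16$. So a Pl\"ucker coordinate of total degree $d$ in $x_0$ has weight $7d-48$, and we need non-zero coordinates of both signs.

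Setting $x_0=0$ is injective on $I_2(S)$, since $I(S)$ is prime. A linear syzygy killed by it is thus of the form $x_0\otimes q$, and so is zero. This gives a non-zero coordinate with $d=0$.

The quadrics in $I_2(S)\cap\Sym^2V'$ are spanned by $x_1x_4-x_2x_5$ and $x_2x_5-x_3x_6$, which have no linear syzygy. So $\sigma(S)$ projects injectively to the span of the monomials involving $x_0$. This gives a non-zero coordinate with $d\geq16$.
\end{proof}

Consequently, some invariant homogeneous polynomial $F_0$ of positive degree in the Pl\"ucker coordinates is non-zero at $\sigma(S)$. It vanishes nowhere on $\Pi$.

\begin{lem}\label{lem:F0}
A power of $F_0$ is a regular section of some $mL_{s_0}$ on $\oM_g$, and it vanishes on $\Delta_i$ for all $i\geq1$.
\end{lem}
\begin{proof}
In cases (Q) and (Tri) we evaluate $F_0$ on the maximal minors of $\Sym^2\pi_*\omega\to\pi_*\omega^2$, as in \cite{CH}. This is a map of vector bundles on the whole of $\oM_g$. It is not onto along $\Delta_i$, because a separating node is a base point of $\omega$ but not of $\omega^2$.

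In case (D), let $a\lambda-\sum b_i\delta_i$ be the class of the closure of the zero divisor of $F_0$ in $\mathcal M_g$. Then $a=ms_0$, and the order of $F_0$ along $\Delta_i$ is $b_i-m$. In particular $b_0\geq m$. Since $i\leq5$ and $s_0\leq54/7<47/6$, the inequalities \eqref{eq:FP} give $b_i>m$ for $i\geq1$.
\end{proof}

We rename that power $F_0$. Let $\overline\Hcal$ be the normalisation of the closure of the graph of $\sigma$, taken in the product of the Hilbert scheme and the Grassmannian. Let $\tau\colon\overline\Hcal\to\Qcal$ be the Stein factorisation of the map to the Grassmannian.

By Lemma \ref{lem:sigma}, the points of $\Hcal$ over $\sigma(S)$ are divisors on $S$, whose class is locally constant. So $\Pi$ is open in the fibre of $\overline\Hcal$ over $\sigma(S)$. Being proper, it is a connected component. Hence $\Pi=\tau^{-1}(y)$ as sets, for a point $y\in\Qcal$ with stabiliser $R$.

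As $\Qcal$ is finite over the Grassmannian, a lift of $y$ to the affine cone has a closed orbit. The closed invariant set $\tau(\overline\Hcal\setminus\Hcal)$ does not contain $y$. So some invariant section $F$ of a positive power of $\OO_\Qcal(1)$ vanishes on that set but not at $y$. We take $F$ divisible by $F_0$, and put
\[\Qcal'=\{F\neq0\},\qquad\Hcal'=\tau^{-1}(\Qcal')\subseteq\Hcal,\qquad\Pcal=\Gamma\cdot\Pi.\]
Then $\Hcal'$ is proper over the affine variety $\Qcal'$, and the orbit $\Gamma y$ is closed in $\Qcal'$. Its reduced preimage is the smooth variety $\Pcal\simeq\Gamma\times^R\Pi$. Lemma \ref{lem:normal} gives
\begin{equation}\label{eq:normal}
N_{\Pcal/\Hcal'}|_\Pi=W\otimes\OO_\Pi(-1).
\end{equation}

\subsection{Sections past the critical value}\label{sec:past}
Suppose that an invariant section of \eqref{eq:bundle} vanishes to order exactly $k$ along $\Pcal$. By \eqref{eq:normal}, its \emph{leading term} along $\Pi$ is a non-zero section of $\Sym^kW^\vee\otimes\OO_\Pi(k-j)$. In other words, it is a form of bidegree $(k-j,k)$ on $U\times W$. In particular,
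\begin{equation}\label{eq:order}
k\geq j.
\end{equation}

\begin{lem}\label{lem:lift}
Let $p\neq0$ be an $R$-invariant form of bidegree $(d,k)$ on $U\times W$, with $k>d$. For some $s_1<s_0$, a multiple of $L_{s_1}$ has a section $F_p$ on $\oM_g$ whose leading term is a power of $p$.
\end{lem}
\begin{proof}
After taking a power of $p$, we may assume that $j=k-d$ is sufficiently divisible. Let $\Ical$ be the ideal of $\Pcal$ in $\Hcal'$. The form $p$ defines a $\Gamma$-invariant element of the target of
\[H^0(\Hcal',\Ical^k\otimes\xi^{-j})\to H^0(\Pcal,\Ical^k/\Ical^{k+1}\otimes\xi^{-j}).\]
We claim that this map is onto. The sheaves $\Ical^i/\Ical^{i+1}\otimes\xi^{-j}$ have no $H^1$: the variety $\Pcal$ is a $\PP^n$-bundle over an affine base, and they restrict to sums of line bundles on the fibres. By the theorem on formal functions, the finite $\OO(\Qcal')$-module $H^1(\Hcal',\Ical^{k+1}\otimes\xi^{-j})$ has zero completion along $\Gamma y$. The cokernel of our map is a submodule of it supported on $\Gamma y$, hence zero.

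Since $\Gamma$ is reductive, $p$ has an invariant lift. After multiplication by a power of $F$, the lift extends to $\Hcal$. After further multiplication by a power of $F_0$, it is regular on $\oM_g$, by Lemma \ref{lem:F0}. Finally $s_1<s_0$, because $j>0$.
\end{proof}

\subsection{The five cases}\label{sec:cases}
In each case we choose a direction $w\in\PP(W)$ and one or more sections $F_p$. In the first four cases we also choose an element $\gamma\in R$ of finite order, such that
\begin{equation}\label{eq:gamma}
\gamma w=w,\qquad H^2(S,\QQ)^\gamma=\QQ H.
\end{equation}
In case (D), $W=H^0(T_S)^\vee$ is the coadjoint representation of $R$, up to a character of finite order. Recall that a vector is semistable for $R$ as soon as it is so for the identity component.

\subsubsection*{(Tri)} Here $W$ is the space of pairs of binary forms of degree $g/2-3\geq1$. Let $w$ be a pair with non-zero resultant. It is semistable, so $p(w)\neq0$ for an invariant $p$ of some bidegree $(0,k)$, $k>0$. Lemma \ref{lem:lift} gives $F_p$.

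\subsubsection*{(D8) and (D9)} Here $W=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, respectively $\mathfrak{sl}_3$. In the first case take $w=(h,h)$ with $h\neq0$ semisimple, and let $\gamma$ exchange the two rulings. In the second, take $w$ semisimple and $\gamma=1$. Again $w$ is semistable, and we choose $p$ and $F_p$ as above.

\subsubsection*{(D6)} Here $\dim W=2$, and $R$ acts on $\PP(W)$ through $\mathfrak S_3$. Let $\gamma$ lift the rotation of order six of the hexagon, and let $w$ be one of its two fixed points. To get an explicit range, we use the divisor of tetragonal curves instead of Lemma \ref{lem:lift}. Its class is $15\lambda-2\delta_0-9\delta_1-15\delta_2-18\delta_3$ \cite{HM}. So it defines a section of $2L_{15/2}$, for which $j=3$. We claim that its multiplicity at a smooth $C\in\Pi$ is at most three.

Since $C$ is cut out by quadrics, it is not trigonal. A general divisor in a $\mathfrak g^1_4$ thus consists of four coplanar points, no three of them collinear. As $I(S)$ is generated by quadrics with linear syzygies, a finite plane section of $S$ has length at most three \cite[Theorem 1.1]{EGHP}. Hence the plane of the four points meets $S$ in a conic. So the only $\mathfrak g^1_4$'s on $C$ are the restrictions $A$ of the three pencils of conics $|f|$ on $S$.

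Since $H-f$ is nef and big, $H^1(S,2f-2H)=0$. Thus $h^0(2A)=3$ and $h^0(K_C-2A)=1$. By the base-point-free pencil trick, the Petri map $H^0(A)\otimes H^0(K_C-A)\to H^0(K_C)$ is onto. The space of pairs $(C,A)$ is smooth \cite[Chapter XXI]{ACG}, and we have just shown that it is unramified over $\mathcal M_7$ at these points. So the tetragonal divisor has at most three branches at $C$, all smooth, which proves the claim.

By \eqref{eq:order} the multiplicity is exactly three, and the leading term is a cubic form $p$ on $W$. Its zeroes form an $\mathfrak S_3$-invariant divisor of degree three on $\PP(W)$. The orbit of $w$ has two points, and there is no fixed point, so $p(w)\neq0$. We let $F_p$ be a sufficiently divisible power of this section. Here $s_1=15/2$, which corresponds to $\alpha=4/15$.

\subsubsection*{(Q)} Here $U$ and $W$ are the spaces of ternary quintic and linear forms. Take any $w$, and $\gamma=1$. An invariant $J$ of binary quintics, of degree $d>0$, gives the $\SL_3$-invariant form $(f,\ell)\mapsto J(f|_{\ell=0})$ of bidegree $(d,5d/2)$. We apply Lemma \ref{lem:lift} to an $R$-invariant power $p$ of each of these forms. Their common zeroes are the pairs for which $f|_{\ell=0}$ vanishes to order at least three at some point. These have codimension two in $\Pi\times\PP(W)$.

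\subsection{The morphism to $\Ma$}
Blow up $\Hcal'$ along $\Pcal$. By \eqref{eq:normal}, the exceptional divisor is $\Gamma\times^R(\Pi\times\PP(W))$. It contains $\Pi_w=\Pi\times\{w\}$.

In case (Q), let $T$ be the whole blow-up, and $s=s_0$. In the other cases, let $T$ be the complement of the strict transform of $\{F_p=0\}$, and let $s\in(s_1,s_0]$ with $\alpha\geq0$. This defines the $\varepsilon$ of the table. The variety $T$ is smooth and contains $\Pi_w$. We denote its exceptional divisor by $E$, and still write $\pi\colon\Ccal\to T$ for the family of curves. Note that
\begin{equation}\label{eq:E}
\OO_T(E)|_{\Pi_w}=\OO_\Pi(-1).
\end{equation}

\begin{prop}\label{prop:map}
The class $L_s$ is big, and:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=0.9cm]
\item $f_\alpha$ induces a morphism $\rho\colon T\to\Ma$, which contracts $\Pi_w$ to a point;
\item the stable curves parametrised by $T\setminus E$ lie outside the stable base locus of $L_s$;
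\item if $\Vcal$ is as in \ref{def:c}, and $D\neq E$ is a prime divisor of $T$ meeting $\Pi_w$, then the general curve of $D$ belongs to $\Vcal$.
\end{enumerate}
\end{prop}
\begin{proof}
Bigness follows from Lemma \ref{lem:big}. Choose a monomial $\Phi=F_0^aF_p^b$ that is a section of a multiple of $L_s$, with $b=0$ if $s=s_0$. Its divisor on $T$ is exactly $jE$, with $j$ as in \eqref{eq:bundle}, because its leading term has bidegree $(0,j)$. This proves (ii).

Let $\Psi$ be any section on $\oM_g$ of the same line bundle as a power $\Phi^l$. By \eqref{eq:order}, $\Psi/\Phi^l$ is regular on $T$. So $T$ maps to the affine open subset $\{\Phi\neq0\}$ of $\Ma$. The projective space $\Pi_w$ is necessarily contracted, which proves (i).

For (iii), note first that some $F_p$ does not vanish on $D$. Outside case (Q) this holds by definition of $T$. In case (Q), the leading terms would otherwise all vanish on the divisor $D\cap E$ of $E$, whereas their common zeroes have codimension two. The general curve of $D$ is stable by \S\ref{sec:hilb}, and the map from the stable locus of $\Hcal$ to $\oM_g$ is smooth. So $D$ dominates either $\oM_g$ or a prime divisor in it, and such a divisor is not contracted by Lemma \ref{lem:big}.
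\end{proof}

\section{The obstruction}\label{sec:obstruction}
In this section we use the analytic topology, and cohomology has rational coefficients.

\subsection{A class of square zero}
The curve $\Ccal_\Pi\subset S\times\Pi$ over $\Pi_w$ is the projectivisation of the vector bundle
\[\mathcal N=\ker\bigl(U\otimes\OO_S\to\OO_S(H-K_S)\bigr),\]
of rank $n$ on $S$. In particular $\Ccal_\Pi$ is smooth, and by flatness so are $\Ccal$ and $\pi^{-1}(E)$ along it. For $t\in T$ close to $\Pi_w$, the fibre $C_t$ lies in a tubular neighbourhood of $\Ccal_\Pi$. We obtain a specialisation map
\[\operatorname{sp}\colon H_2(C_t)\to H_2(\Ccal_\Pi)\to H_2(S),\qquad\operatorname{sp}[C_t]=H-K_S.\]

\begin{prop}\label{prop:obstruction}
Let $\Ucal\to M$ be a good moduli space, with $\Ucal$ of finite type and with affine diagonal, and let $\Xcal\to\Ucal$ be a family of curves. Let $\rho\colon T\to M$ contract $\Pi_w$ to a point $x$. Let $T^\circ\subseteq T\setminus E$ be a Zariski open subset that meets every prime divisor $D\neq E$ with $D\cap\Pi_w\neq\emptyset$. Suppose that $\rho|_{T^\circ}$ lifts to $\Ucal$, and that $\Xcal$ pulls back to $\Ccal|_{T^\circ}$. Then:
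\begin{enumerate}[label=\textup{(\roman*)},leftmargin=0.9cm]
\item there is a class $a\in H^2(S)$ with $a^2=0$, such that $a\cdot\operatorname{sp}[C']>0$ for every irreducible component $C'$ of $C_t$ and all $t\in T^\circ$ close to $\Pi_w$;
\item the curve $X$ over the closed point of $\Ucal$ above $x$ is not Gorenstein;
\item if $\gamma\in R$ has finite order, fixes $w$ and preserves $T^\circ$, and if the lift and the isomorphism of families come from an open substack of $\oM_g$, then we can choose $a$ with $\gamma^*a=a$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a class near $X$.} By \S\ref{sec:AHR}, \'etale locally around $x$ we have $\Ucal=[Z/G]$. We view $\Xcal$ as a $G$-equivariant family over $Z$, with fibre $X$ over $o$. Let $\Xcal_r$ be its restriction to $Z_r$.

A family of curves is \'etale locally projective. So for small $r$ there is a line bundle $\Lcal$ on $\Xcal_r$ that is ample on the fibres; we do not ask that it be equivariant. Tensoring its translates by representatives of the components of $\sK$, we may assume that $c_1(\Lcal)$ is $\sK$-invariant.

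Let $\sK'$ be the commutator subgroup of the identity component of $\sK$. It is connected and semisimple, so $H^i(B\sK')=0$ for $i=1,2,3$. Since $X$ has no cohomology above degree two, the Serre spectral sequence shows that
\[H^2_{\sK'}(X)\xrightarrow{\ \sim\ }H^2(X),\qquad H^4(B\sK')\twoheadrightarrow H^4_{\sK'}(X).\]
The $\Xcal_r$ form a basis of neighbourhoods of the compact space $X$, so $H^*_{\sK'}(X)=\varinjlim H^*_{\sK'}(\Xcal_r)$. After decreasing $r$, then, $c_1(\Lcal)$ lifts to a $\sK/\sK'$-invariant class $\beta\in H^2_{\sK'}(\Xcal_r)$ such that
\begin{equation}\label{eq:square}
\beta^2\text{ is pulled back from }H^4(B\sK').
\end{equation}
We now fix $r$, and take $\Omega$ as in Lemma \ref{lem:KN}.

\smallskip
\emph{Step 2: a neighbourhood of $\Pi_w$.} Let $B$ be a tubular neighbourhood of $\Pi_w$ in the pair $(T,E)$, and put
\[B^\times=B\setminus E,\qquad B^\circ=B\cap T^\circ,\qquad\Sigma=B^\times\setminus B^\circ.\]
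If $B$ is small enough, then:
\begin{itemize}[leftmargin=0.5cm]
\item $\rho|_B$ lifts to the \'etale neighbourhood $Z\git G$, with image in $\Omega$;
\item $\Ccal|_B$ is a complex manifold;
\item $\Sigma$ has complex codimension at least two;
\item the non-integral fibres lie over a subset of $B$ of codimension at least three.
\end{itemize}
For the last point, a subvariety of codimension at most two in $T$ that met $\Pi_w$ would meet it in codimension at most two, and we apply Lemma \ref{lem:integral}.

By \eqref{eq:E}, $B^\times$ is homotopy equivalent to the circle bundle of $\OO_{\PP^n}(-1)$, which is a sphere of dimension $2n+1$. Hence
\begin{equation}\label{eq:H4}
H^4(B^\times)=0.
\end{equation}
As $\Sigma$ has real codimension at least four, $B^\circ$ is $2$-connected.

\smallskip
\emph{Step 3: pulling back.} The map $B^\circ\to[Z/G]$ consists of a $G$-torsor $P\to B^\circ$ and an equivariant map $e\colon P\to Z$. Choose a $\sK$-subtorsor mapping into $Z_r$, by Lemma \ref{lem:KN}. The associated $\sK/\sK'$-torsor is trivial, because $B^\circ$ is $2$-connected and the identity component of $\sK/\sK'$ is a torus. So we get a $\sK'$-subtorsor $P'$ mapping into $Z_r$, and
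\[\Ccal|_{B^\circ}=(P'\times_{Z_r}\Xcal_r)/\sK'.\]
The class $\beta$ therefore induces a class $A\in H^2(\Ccal|_{B^\circ})$. It has positive degree on every component of every fibre. By \eqref{eq:square},
\[A^2=\pi^*u\qquad\text{for some }u\in H^4(B^\circ).\]

\smallskip
\emph{Step 4: the square vanishes.} Since $\pi^{-1}(\Sigma)$ has complex codimension at least two, $A$ extends uniquely to the manifold $\Ccal|_{B^\times}$. We use the Gysin map of the proper morphism $\pi\colon\Ccal|_{B^\times}\to B^\times$. By the projection formula and \eqref{eq:H4},
\[(2g-2)\,u=\pi_*\bigl(c_1(\omega_\pi)\,A^2\bigr)\big|_{B^\circ}=0.\]
So $A^2$ comes from $H^4$ with supports in $\pi^{-1}(\Sigma)$. This group is the product of one copy of $\QQ$ for each component of codimension two.

Let $\Sigma'$ be a component of $\Sigma$ of codimension two. The general fibre over it is integral, and $\pi$ is flat. So $\pi^{-1}(\Sigma')$ is irreducible, and $\pi$ is smooth at its general point. It follows that
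\[\pi^*\colon H^4_\Sigma(B^\times)\to H^4_{\pi^{-1}(\Sigma)}(\Ccal|_{B^\times})\]
is onto. Thus $A^2\in\pi^*H^4(B^\times)$, and $A^2=0$ on $\Ccal|_{B^\times}$.

\smallskip
\emph{Step 5: passing to $S$.} Let $Y\subseteq\Ccal|_B$ be a tubular neighbourhood of $\Ccal_\Pi$ in the pair $(\Ccal,\pi^{-1}(E))$, and put $Y^\times=Y\setminus\pi^{-1}(E)$. By \eqref{eq:E}, $Y^\times$ is homotopy equivalent to the tautological circle bundle over $\Ccal_\Pi=\PP(\mathcal N)$. This is the sphere bundle of $\mathcal N$ over $S$, with fibres of dimension $2n-1$. Hence the ring homomorphism
\[H^*(S)\to H^*(\Ccal_\Pi)=H^*(Y)\to H^*(Y^\times)\]
is an isomorphism in degrees at most four. Let $a\in H^2(S)$ correspond to $A|_{Y^\times}$. Then $a^2=0$. For $t\in T^\circ$ close to $\Pi_w$ we have $C_t\subset Y^\times$, and $a\cdot\operatorname{sp}[C']=A\cdot[C']>0$. This proves (i).

\smallskip
Suppose now that $X$ is Gorenstein. Then the relative dualising sheaf is an equivariant line bundle on $\Xcal_r$ for small $r$. Ampleness was not used to prove $a^2=0$, so we may repeat the argument with $\beta$ its equivariant Chern class. We get $A=c_1(\omega_\pi)$. On $\Ccal_\Pi$ this class equals $H+c_1(\OO_\Pi(1))$, and the second term dies on the circle bundle. So $a=H$, which is absurd because $H^2>0$. This proves (ii).

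\smallskip
For (iii), note that $A$ does not depend on the choices in Step 3. The $\sK$-subtorsor is unique up to homotopy. Two $\sK'$-subtorsors of it differ by a map $B^\circ\to\sK/\sK'$, which is homotopic to a constant because $B^\circ$ is simply connected; and $\beta$ is $\sK/\sK'$-invariant.

Now take $B$ and $Y$ invariant under $\gamma$. The map $T^\circ\to\oM_g$ is invariant under $\gamma$, up to the isomorphism given by the action of $\gamma$ on $\Ccal$. The lift of $\rho|_B$ to $Z\git G$ is invariant too, as it is determined by its value on $\Pi_w$. So $\gamma$ lifts to an automorphism of $P$ that commutes with $G$, preserves $e$, and induces the given action on $\Ccal$. It carries one choice of $P'$ to another. Hence $\gamma^*A=A$, and $\gamma^*a=a$.
\end{proof}

\subsection{Proof of the Theorem}
Bigness is part of Proposition \ref{prop:map}. Suppose given a modular interpretation, and let $T^\circ\subseteq T\setminus E$ be the locus of stable curves belonging to $\Vcal$. By Proposition \ref{prop:map}(i) and (iii), the hypotheses of Proposition \ref{prop:obstruction} hold.

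In the first four cases, take $\gamma$ as in \eqref{eq:gamma}. The class $a$ is then a multiple of $H$. It is non-zero, since $a\cdot(H-K_S)>0$. This contradicts $a^2=0$ and proves (1).

In case (Tri), the curve $X$ is not Gorenstein. Suppose that $\Vcal$ contains all the stable curves outside the stable base locus. By Proposition \ref{prop:map}(ii), $T^\circ$ is then the whole stable locus of $T\setminus E$. Let $\ell$ be a curve in either ruling of $S$, and let $C'\in|H-K_S-\ell|$ be general. The curve $\ell\cup C'$ is stable, with $m=\ell\cdot C'$ nodes, and defines a point $t_0\in\Pi_w$.

Near $t_0$, the locus $\Lambda\subset T$ where all $m$ nodes persist is cut out by $m$ equations. It meets $\Pi_w$ in codimension $m$, by the proof of Lemma \ref{lem:integral}. So $\Lambda\cap E$ has codimension $m$ in $E$, and $\Lambda$ is not contained in $E$. Thus there are points $t\in T^\circ$ arbitrarily close to $t_0$ such that a component of $C_t$ specialises to $\ell$. Hence $a$ is positive on both rulings, and $a^2>0$. This contradiction proves (2).\qed

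\subsection{Proof of the Corollary}
We use cases (Q) and (Tri), with $s=s_0$. On either of the two stacks of Gorenstein curves in the statement, $\pi_*\omega$ and $\pi_*\omega^2$ are vector bundles, and $\delta$ is defined by the first formula in \eqref{eq:mumford}. As in Lemma \ref{lem:F0}, $F_0$ is thus a section of $mL_{s_0}$ on the whole stack.

A curve is $\alpha$-semistable if $K+\alpha\delta$ has non-negative weight on all its test configurations \cite[\S2.3]{TV}. If $F_0(C)\neq0$, then $F_0$ gives a non-zero invariant section on each test configuration of $C$, so $C$ is $\alpha$-semistable. In particular, the whole stable locus $\Hcal''\subseteq\Hcal'$ maps to the semistable locus $\Ucal$.

Suppose that $\Ucal$ has a good moduli space $M$ as in the statement. A power of $F_0$ descends to a section of an ample line bundle on $M$. So $\Hcal''$ maps to the affine open subset $\{F_0\neq0\}$ of $M$. By Hartogs' theorem this map extends to $\Hcal'$, and it contracts $\Pi$. We apply Proposition \ref{prop:obstruction}(ii), with $T^\circ$ the stable locus of $T\setminus E$, and find a curve in $\Ucal$ that is not Gorenstein. This is absurd.\qed

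\begin{rem}
We end with a heuristic, which is not used above. The object missing over $x$ is the zero locus of the \emph{zero} section of $\OO_S(H-K_S)$, and this is a surface. In case (Tri) it can be replaced by a curve. The members of $\Pi$ determine triple covers of $\PP^1$, and these degenerate to the square-zero extension of $\OO_{\PP^1}$ by $\OO(-g/2-1)^{\oplus2}$, which is nowhere Gorenstein. This matches the existence of classes of square zero on $\PP^1\times\PP^1$. Non-Gorenstein triple covers also occur in Deopurkar's compactifications of spaces of trigonal curves \cite{Deo}. In the other four cases, the Theorem says that no such replacement exists.
\end{rem}

\end{document}
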